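\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.5cm,right=3.5cm,top=3cm,bottom=3cm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\capac}{\operatorname{cap}}
\newcommand{\Sym}{\operatorname{Sym}}

\title{Julia Sets of Permutable Quasiregular Maps in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two permutable transcendental entire functions of finite order have the same Julia set. We obtain the same conclusion, with no restriction on growth, if neither function has an unbounded fast escaping wandering domain, or if one of them has a multiply connected Fatou component. The results are proved for quasiregular maps of the plane of transcendental type. In particular, in dimension two the fast escaping sets need not be contained in the Julia sets, as is assumed in the theorems of Bergweiler--Hinkkanen and Tsantaris. The main tool is Ritt's theory of polynomial decompositions.
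\end{abstract}

\maketitle

\section{Introduction and Results}

The iteration theory of Fatou and Julia associates to a holomorphic map $f$ its \textit{Julia set} $\J(f)$, the set of points near which the iterates $f^n$ fail to be normal. Two maps $f$ and $g$ are \textit{permutable} if $f\circ g=g\circ f$. Fatou \cite{Fatou} and Julia \cite{Julia} showed that permutable rational maps of degree at least two have the same Julia set. Baker asked whether this remains true for transcendental entire functions (see \cite{Baker,Ng}), and the question is still open. A recent survey is \cite{Kumar}.

Langley \cite{Langley} gave a positive answer for functions of finite order without wandering domains. Bergweiler and Hinkkanen \cite{BH} introduced the \textit{fast escaping set} $\A(f)$ and gave a positive answer when $\A(f)\subset\J(f)$ and $\A(g)\subset\J(g)$, that is, when there are no fast escaping wandering domains. Benini, Rippon and Stallard \cite{BRS} allowed such domains provided that they are all multiply connected, and Ferreira \cite{Ferreira} extended this to functions with finitely many poles. To our knowledge, simply connected fast escaping wandering domains have so far been handled only for functions of special form.

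Bergweiler and Nicks \cite{BN} defined the Julia set of a quasiregular map of transcendental type (see section 2). In this setting Tsantaris proved the following.

\begin{theorem}[{\cite[Theorem 1.2]{T}}]\label{old}
If $f,g:\mathbb{R}^d\to\mathbb{R}^d$ are permutable quasiregular maps of transcendental type with $\A(f)\subset\J(f)$ and $\A(g)\subset\J(g)$, then $\J(f)=\J(g)$.
\end{theorem}

Since $\J(f)\subset\partial\A(f)$, the hypothesis forces both fast escaping sets to have empty interior. We show that in the plane it is enough for the components of the interiors to be bounded, and that for maps of finite order no dynamical hypothesis is needed at all.

Let $M(r,f)=\max_{|z|=r}|f(z)|$. The \textit{lower order} of $f$ is $\liminf_{r\to\infty}\log\log M(r,f)/\log r$. A \textit{tract} of $f$ is a component of $\{|f|>R\}$, and $f$ has \textit{finitely many tracts} if the number of these components is bounded independently of $R$. The set $\A_R(f)$ and the notion of a spider's web are recalled in section 2.

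\begin{theorem}\label{main}
Let $f,g:\C\to\C$ be permutable quasiregular maps of transcendental type. Then $\J(f)=\J(g)$ in each of the following cases.
\begin{enumerate}
\item[(a)] Neither the interior of $\A(f)$ nor the interior of $\A(g)$ has an unbounded component.
\item[(b)] Both maps have finite lower order or, more generally, finitely many tracts.
\item[(c)] $\A_R(f)$ is a spider's web. Here nothing is assumed about $g$.
\end{enumerate}
Moreover, if the interior of $\A(f)$ has no unbounded component, then $\J(g)\subset\J(f)$.
\end{theorem}

For an entire function, the components of the interior of $\A(f)$ are the fast escaping wandering domains. If $f$ has a multiply connected Fatou component, then $\A_R(f)$ is a spider's web. For both facts see \cite{BH,RS}. Thus we obtain the following.

\begin{corollary}\label{entire}
Let $f$ and $g$ be permutable transcendental entire functions. Then $\J(f)=\J(g)$ if both have finite order, or if neither has an unbounded fast escaping wandering domain, or if one of them has a multiply connected Fatou component.
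\end{corollary}

The first case removes the hypothesis on wandering domains from Langley's theorem. The second contains the theorem of Benini, Rippon and Stallard, because multiply connected Fatou components are bounded \cite{Baker}. The third confirms a suggestion made at the end of \cite{BRS}.

We call a quasiregular map $f:\C\to\C$ \textit{locally proper} if every component of the preimage of every disc is bounded. Theorem \ref{main} will be reduced to the following special case.

\begin{theorem}\label{proper}
Let $f,g:\C\to\C$ be permutable, locally proper quasiregular maps of transcendental type. Then $\J(f)=\J(g)$.
\end{theorem}

Like the earlier authors, we follow Fatou in proving that $g^{-1}(\J(f))\subset\J(f)$. For locally proper maps we view the equation $g\circ f^n=f^n\circ g$ on a large disc as an identity between polynomials. Ritt's theorems then show that $f^n$ sends points with the same image under $g$ to points that differ by a global symmetry of $g$. The use of Ritt's theory for proper maps between discs goes back at least to Ng and Wang \cite{NW}. In cases (a) and (b) we show that a failure of Fatou's inclusion would itself force both maps to be locally proper.

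\textbf{Remark:} We do not settle Baker's question in full, and we prove nothing new for $d\geq3$. The case that remains in the plane is described in section 6.

Section 2 collects background material. Theorem \ref{proper} is proved in section 3. Section 4 contains estimates on the rate of escape and the proof of Theorem \ref{main}(c). The rest of Theorem \ref{main} is proved in section 5, and section 6 discusses examples.

\section{Background on quasiregular maps and polynomial decompositions}

We refer to \cite{AIM,Rickman} for the theory of quasiregular maps. Our quasiregular maps are non-constant and, unless stated otherwise, defined on $\C$. Such a map is of \textit{transcendental type} if it has no limit at $\infty$. We write $B(r)=\{|z|<r\}$. A \textit{critical point} is a point where the map is not locally injective. We say that $R>0$ is \textit{regular} for $\varphi$ if no critical value of $\varphi$ has modulus $R$. All but countably many $R$ are regular.

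By Sto\"ilow's theorem a $K$-quasiregular map can be written as $\varphi=\Phi\circ\chi$, with $\Phi$ entire and $\chi$ a $K$-quasiconformal homeomorphism of $\C$. For some constant $C$ and all large $|z|$ we have
\begin{equation}\label{holder}
C^{-1}|z|^{1/K}\leq|\chi(z)|\leq C|z|^K.
\end{equation}

\begin{lemma}\label{basic}
Let $\varphi$ and $H$ be quasiregular.
\begin{enumerate}
\item[(i)] Let $u_1,u_2$ be continuous on a domain $D$, with $\varphi\circ u_1=\varphi\circ u_2=H$ there. If $u_1=u_2$ on a non-empty open set, then $u_1=u_2$ on $D$.
\item[(ii)] If $R$ is regular for $\varphi$, then each component of $\varphi^{-1}(B(R))$ either is a bounded Jordan domain or has a simple curve tending to $\infty$ in its boundary.
\item[(iii)] If $\varphi$ is not locally proper, then $M(r,\varphi)\geq\exp(r^c)$ for some $c>0$ and all large $r$.
\item[(iv)] If $\varphi$ has finite lower order, then it has finitely many tracts.
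\end{enumerate}
\end{lemma}

\begin{proof}
Write $\varphi=\Phi\circ\chi$ and $H=\Psi\circ\chi'$. The maps $\chi\circ u_i\circ\chi'^{-1}$ are continuous, and holomorphic off a discrete set. Hence they are holomorphic, and (i) follows.

The components of $\{|\varphi|=R\}$ are Jordan curves and simple curves tending to $\infty$ in both directions. By the maximum principle, a component of $\varphi^{-1}(B(R))$ with a Jordan curve in its boundary is the inside of that curve. This gives (ii).

An entire function that is non-constant and bounded on a curve tending to $\infty$ has lower order at least $1/2$. An entire function of lower order $\lambda$ has at most $\max\{1,2\lambda\}$ tracts. These are the theorems of Wiman and of Denjoy--Carleman--Ahlfors; see \cite[Chapters 6 and 8]{Hayman}. Together with (ii) and \eqref{holder} they give (iii) and (iv).
\end{proof}

If $W$ is a domain and $Y$ is a bounded component of $\varphi^{-1}(W)$, then $\varphi:Y\to W$ is proper, and in particular onto. It follows that paths can always be lifted by a locally proper map. Compositions of locally proper maps are locally proper.

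For $O$ open and $E\subset O$ compact, $\capac(O,E)$ is the infimum of $\int|\nabla u|^2$ over the non-negative $u\in C_0^\infty(O)$ with $u\geq1$ on $E$. If $\varphi$ is $K$-quasiregular, then by \cite[Theorem II.10.10]{Rickman}
\begin{equation}\label{KI}
\capac(\varphi(O),\varphi(E))\leq K\capac(O,E).
\end{equation}

Let $f$ be of transcendental type. Following \cite{BN}, $\J(f)$ is the set of points $z$ such that $\C\setminus\bigcup_{n\geq1}f^n(U)$ has capacity zero for every neighbourhood $U$ of $z$. For entire functions this is the classical Julia set. Let $M^n(R,f)$ denote the $n$th iterate of $r\mapsto M(r,f)$, and choose $R$ with $M^n(R,f)\to\infty$. Put
\[
\A_R(f)=\{z:|f^n(z)|\geq M^n(R,f)\text{ for all }n\geq0\},\qquad \A(f)=\bigcup_{L\geq0}f^{-L}(\A_R(f)).
\]
The set $\A(f)$ does not depend on $R$, and it agrees with the fast escaping set used in \cite{T}; see \cite{BDF}. A \textit{spider's web} is a connected set that contains the boundaries of an increasing sequence of bounded simply connected domains exhausting $\C$. We write $BO(f)$ for the set of points with bounded orbit.

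\begin{theorem}[{\cite[Theorems 1.3, 1.6, 1.11]{BN}, \cite[Theorems 1.1, 1.2]{BFN}}]\label{julia}
Let $f:\C\to\C$ be quasiregular of transcendental type.
\begin{enumerate}
\item[(i)] $\J(f)$ is closed, completely invariant and of positive capacity. Also $\J(f^m)=\J(f)$ for $m\geq1$, and $\J(\psi\circ f\circ\psi^{-1})=\psi(\J(f))$ for quasiconformal $\psi$.
\item[(ii)] If an open set $U$ meets $\J(f)$, then $\bigcup_{n\geq1}f^n(U)$ contains every point whose backward orbit is infinite.
\item[(iii)] $\J(f)\subset\partial BO(f)\cap\partial\A(f)$.
\item[(iv)] If $\log\log M(r,f)/\log\log r\to\infty$ as $r\to\infty$, then $\J(f)=\partial\A(f)$.
\end{enumerate}
\end{theorem}

The next lemma is Fatou's argument in the form given in \cite[Lemma 3.3]{T}.

\begin{lemma}\label{fatou}
If $f,g$ are of transcendental type and $g^{-1}(\J(f))\subset\J(f)$, then $\J(g)\subset\J(f)$.
\end{lemma}

\begin{proof}
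Let $U$ be a neighbourhood of a point of $\J(g)$. As $\J(f)$ has positive capacity, some $g^n(U)$ meets it. Hence $U$ meets the closed set $\J(f)$.
\end{proof}

Finally we need the results of Ritt \cite{Ritt}, as completed by Engstrom and Tortrat. The following statement combines Lemma 2.8 and Theorem 2.17 of \cite{ZM}. Here $T_m$ is the Chebyshev polynomial.

\begin{theorem}\label{ritt}
Let $a,b,c,d$ be non-constant polynomials with $a\circ b=c\circ d$. Then there are polynomials with
\[
a=u\circ\hat a,\quad c=u\circ\hat c,\quad b=\hat b\circ v,\quad d=\hat d\circ v,\quad \hat a\circ\hat b=\hat c\circ\hat d,
\]
such that, up to composing $\hat a$ and $\hat b$ on both sides with polynomials of degree one, $(\hat a,\hat b)$ is one of
\[
(T_m,T_k),\qquad (z^sP(z)^m,\,z^m),\qquad (z^m,\,z^sP(z^m)),
\]
where $m,k\geq1$, $s\geq0$ and $P$ is a polynomial.
\end{theorem}

Powers and Chebyshev polynomials have at most two critical values in $\C$. So if $\hat b$ has three or more, then $\hat a$ is $z^m$ up to polynomials of degree one.

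\section{Proof of Theorem \ref{proper}}

Throughout this section $f$ and $g$ are as in Theorem \ref{proper}.

\begin{lemma}\label{critical}
The map $f$ takes every value infinitely often. Moreover there is a bounded set $W$ such that the number of distinct values taken by $f^n$ at its critical points in $W$ tends to $\infty$ with $n$.
\end{lemma}

\begin{proof}
For large regular $R$ let $Y_R$ be the component of $f^{-1}(B(R))$ containing $0$, and let $e(R)$ be the degree of $f:Y_R\to B(R)$. These Jordan domains exhaust $\C$, so $e(R)\to\infty$ by Picard's theorem. This gives the first claim.

Suppose that all critical values of $f$ lie in $B(R)$. For $R'>R$ the Riemann--Hurwitz formula shows that $f^{-1}(B(R))\cap Y_{R'}$ is connected. Then $e(R')=e(R)$, which is impossible. So $f$ has infinitely many critical values.

Take a disc $U$ meeting $\J(f)$. By Theorem \ref{julia}(ii) we have $\bigcup_{k\geq1}f^k(U)=\C$, so $\overline U\subset\bigcup_{k=1}^mf^k(U)$ for some $m$. The bounded open set $W=\bigcup_{k=0}^{m-1}f^k(U)$ satisfies $f(W)\supset W$, and so the sets $f^n(W)$ increase to $\C$. If $x\in W$ and $f^{n-1}(x)$ is a critical point $c$ of $f$, then $x$ is a critical point of $f^n$ with value $f(c)$. The second claim follows.
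\end{proof}

Let $\Sym(g)$ be the group of homeomorphisms $\psi$ of $\C$ with $g\circ\psi=g$.

\begin{lemma}\label{sym}
The group $\Sym(g)$ is finite and consists of quasiconformal maps.
\end{lemma}

\begin{proof}
Write $g=G\circ\chi$ with $G$ entire. As in the proof of Lemma \ref{basic}(i), each $\chi\circ\psi\circ\chi^{-1}$ is holomorphic, so it is an affine map preserving $G$. Its derivative has modulus one, since $G$ is not constant. It is not a non-trivial translation, since $G$ would then be bounded on a line. Commutators of affine maps are translations, so the group is abelian and consists of rotations about a common point. As $G$ is not constant, it is finite.
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{key}
Let $V$ be a disc and let $\sigma:V\to\C$ be bounded and continuous, with $g\circ\sigma=g$. Then for every large $n$ there is $\psi_n\in\Sym(g)$ such that
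\[
f^n\circ\sigma=\psi_n\circ f^n\quad\text{on }V.
\]
\end{lemma}

\begin{proof}
Let $E$ be a closed disc containing $V$, $\sigma(V)$ and the set $W$ of Lemma \ref{critical}. Let $N$ be the number of critical points of $g$ in $E$. Fix any $n$ so large that $f^n$ takes at least $N+3$ distinct values at its critical points in $E$, and put
\[
h=g\circ f^n=f^n\circ g.
\]

Let $R$ be regular for $h$, $g$ and $f^n$, and so large that $\Delta=B(R)$ contains $h(E)$. Let $Y$ be the component of $h^{-1}(\Delta)$ containing $E$. Let $Y_1$ be the component of $g^{-1}(\Delta)$ containing $f^n(Y)$, and $Y_2$ the component of $f^{-n}(\Delta)$ containing $g(Y)$. These are bounded Jordan domains. The four maps
\begin{equation}\label{square}
g:Y_1\to\Delta,\qquad f^n:Y\to Y_1,\qquad f^n:Y_2\to\Delta,\qquad g:Y\to Y_2
\end{equation}
are proper, and they restrict to coverings between the boundary curves.

We first turn these maps into polynomials. Let $X$ be one of $Y,Y_1,Y_2$, let $\pi_X$ be its map onto $\Delta$, and let $e_X$ be the degree of $\pi_X$. Choose a homeomorphism $\theta_X$ from $\partial X$ to the unit circle with $\pi_X=R\,\theta_X^{e_X}$. Attach $\{|\zeta|\geq1\}\cup\{\infty\}$ to $\overline X$ along $\theta_X$, and extend $\pi_X$ by $R\zeta^{e_X}$. This gives a branched covering of spheres. On $\partial Y$ we have $(\theta_{Y_1}\circ f^n)^{e_{Y_1}}=\theta_Y^{e_Y}$, so $\theta_{Y_1}\circ f^n=\omega\,\theta_Y^{e}$, where $e=e_Y/e_{Y_1}$ and $\omega$ is a root of unity. Thus $f^n:Y\to Y_1$ extends by $\zeta\mapsto\omega\zeta^e$. The map $g:Y\to Y_2$ extends in the same way, and the extended square still commutes.

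Give the three spheres the complex structures pulled back by the maps $\pi_X$, and uniformize them, keeping $\infty$ at $\infty$. The four extended maps become holomorphic, with $\infty$ as the only preimage of $\infty$. So the maps \eqref{square} are restrictions of polynomials $a,b,c,d$ respectively, with $a\circ b=c\circ d$ and $Y_1=a^{-1}(\Delta)$.

Now apply Theorem \ref{ritt}. Let $x\in E$ be a critical point of $b=\hat b\circ v$. Either $b(x)$ is a critical value of $\hat b$, or $x$ is a critical point of $v$. In the latter case $x$ is a critical point of $d=\hat d\circ v$, hence of $g$, and there are at most $N$ such points. So $\hat b$ has at least three critical values, and $\hat a$ is $z^m$ up to polynomials of degree one. The fibres of $\hat a$ are therefore the orbits of a finite group of rotations. These rotations preserve $a=u\circ\hat a$, so they restrict to homeomorphisms of $Y_1$ that preserve $g$.

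For $x\in V$ we have $d(\sigma(x))=d(x)$. Since $\hat a\circ b=\hat c\circ d$, the points $f^n(\sigma(x))$ and $f^n(x)$ lie in one fibre of $\hat a$. Thus $V$ is covered by finitely many relatively closed sets of the form $\{f^n\circ\sigma=\psi\circ f^n\}$, where $\psi$ is one of the rotations. One of these sets has an interior point. Both $f^n\circ\sigma$ and $\psi\circ f^n$ give $h$ when followed by $g$, so by Lemma \ref{basic}(i) they agree on $V$.

For each admissible $R$ we have now found a homeomorphism $\psi$ of $Y_1$ with $g\circ\psi=g$ and $f^n\circ\sigma=\psi\circ f^n$ on $V$. The number $n$ was chosen independently of $R$. As $R\to\infty$ the domains $Y_1$ increase to $\C$. The corresponding maps $\psi$ agree on the open set $f^n(V)$, so by Lemma \ref{basic}(i) they extend one another. Together they define $\psi_n\in\Sym(g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{proper}]
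Suppose that $g(z)\in\J(f)$, and let $D$ be a disc centred at $z$. Since $\J(f)$ is uncountable, there is $x\in\J(f)$ such that $g(x)$ is not a critical value of $g$. By Lemma \ref{critical} and Theorem \ref{julia}(ii), for some $k$ we have
\[
g(x)\in f^k(g(D))=g(f^k(D)).
\]
Choose $y\in f^k(D)$ with $g(y)=g(x)$. The map $g$ is a local homeomorphism at $y$. So on a small disc $V$ about $x$ there is a bounded continuous $\sigma$ with $g\circ\sigma=g$ and $\sigma(x)=y$.

Let $\psi_n$ be given by Lemma \ref{key}. On $V$ we have
\[
\psi_{n+1}\circ f\circ f^n=f^{n+1}\circ\sigma=f\circ\psi_n\circ f^n.
\]
So $\psi_{n+1}\circ f=f\circ\psi_n$ on the open set $f^n(V)$. Both sides give $g\circ f$ when followed by $g$, and by Lemma \ref{basic}(i) they agree on $\C$.

By Lemma \ref{sym} there are a large $n$ and $m\geq1$ with $\psi_{n+m}=\psi_n$. The quasiconformal map $\psi_n$ then commutes with $f^m$, and so it preserves $\J(f^m)=\J(f)$. Hence $f^n(y)=\psi_n(f^n(x))\in\J(f)$. By complete invariance $y\in\J(f)$, and $D$ meets $\J(f)$.

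As $D$ was arbitrary, $z\in\J(f)$. Lemma \ref{fatou} gives $\J(g)\subset\J(f)$, and the reverse inclusion follows by symmetry.
\end{proof}

\section{Rates of escape and proof of Theorem \ref{main}(c)}

From now on $f$ and $g$ are arbitrary permutable quasiregular maps of transcendental type. We write $M(r)=M(r,f)$. For a bounded set $X$, let $T(X)$ be the union of $X$ and its bounded complementary components.

By \cite[Lemmas 3.3 and 3.4]{Berg}, $M(2r)/M(r)\to\infty$ and $\log M(r)/\log r\to\infty$. By \cite[Lemma 4.1]{BFLM} there is $c>0$ such that, for large $r$, the set $f(B(4r))$ contains a circle about $0$ of radius at least $cM(2r)$. Choose $R_0\geq4$ so large that for $r\geq R_0$ this holds, $cM(2r)\geq4M(r)$ and $M(r)\geq r^2$. Since $f(T(X))\subset T(f(X))$ by \cite[Proposition 2.4]{BDF}, induction gives
\begin{equation}\label{hull}
T(f^n(B(4r)))\supset B(4M^n(r))\qquad(r\geq R_0,\ n\geq0).
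\end{equation}

Put $R_n=M^n(R_0)$. Then $R_{n+1}\geq R_n^2$, and $\log R_n/K^n\to\infty$ for every $K\geq1$. Choose $p\geq0$ with $M(4R_0,g)\leq R_p$. By \eqref{hull} and the maximum principle,
\begin{equation}\label{compare}
M(R_n,g)\leq M(4R_0,g\circ f^n)=M(4R_0,f^n\circ g)\leq R_{n+p}.
\end{equation}

We define the \textit{level} of a point $z$ by
\[
\ell(z)=\sup\{k\in\mathbb{Z}:|f^n(z)|\geq R_{n+k}\text{ for all large }n\}\in\mathbb{Z}\cup\{-\infty\}.
\]
If $|f^n(z)|<R_{n+k}$ for one $n$, then this holds for all larger $n$. So ``all large $n$'' may be replaced by ``infinitely many $n$''. We have $\ell(f(z))=\ell(z)+1$ and $\A(f)=\{\ell>-\infty\}$. By \eqref{compare}, $\ell(z)=-\infty$ implies $\ell(g(z))=-\infty$. This is the inclusion $g^{-1}(\A(f))\subset\A(f)$ of \cite[Lemma 3.2]{T}.

The next lemma uses a capacity estimate of the kind found in \cite{BFN}.

\begin{lemma}\label{level}
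Let $\varphi$ be a quasiregular map of transcendental type that commutes with $f$. Let $\Omega$ be a domain with $\varphi(\Omega)\subset B(R_k)$. If $z\in\Omega$ and $\ell(z)>k$, then $|\ell(w)-\ell(z)|\leq1$ for all $w\in\Omega$.
\end{lemma}

\begin{proof}
It is enough to show that $\ell(w)\geq\ell(z)-1$, since if $\ell(w)>\ell(z)$ we may exchange $z$ and $w$. Put $l=\ell(z)$ and suppose that $\ell(w)\leq l-2$. For large $n$ we then have
\[
|f^n(w)|<R_{n+l-1}<R_{n+l}\leq|f^n(z)|.
\]
Join $w$ to $z$ by an arc $\gamma$, and let $O$ be a bounded domain with $\gamma\subset O\subset\Omega$.

Let $R_{n+l-1}<t<R_{n+l}$. The circle $\{|\zeta|=t\}$ meets $f^n(\gamma)$. It is not contained in $f^n(O)$, because $\varphi(f^n(O))=f^n(\varphi(O))\subset B(R_{n+k})$, whereas $M(t,\varphi)\geq t>R_{n+k}$ for large $n$. So any function $u$ admissible for $\capac(f^n(O),f^n(\gamma))$ takes both values $0$ and $1$ on this circle. By the Cauchy--Schwarz inequality the integral of $|\nabla u|^2$ over the circle is at least $2/(\pi t)$.

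Let $f$ be $K$-quasiregular. Integrating in $t$ and using \eqref{KI}, we obtain
\[
\frac1\pi\log R_{n+l}\leq\frac2\pi\log\frac{R_{n+l}}{R_{n+l-1}}\leq\capac(f^n(O),f^n(\gamma))\leq K^n\capac(O,\gamma).
\]
This is false for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
The function $\ell$ is bounded below on $\A_R(f)$. So there is a bounded domain $G\supset B(4R_0)$ such that $\ell$ is bounded below on $\partial G$. Let $\varphi$ be $f$ or $g$, and suppose that some $\varphi^{-1}(B(R_k))$ has an unbounded component $\Omega$.

By \eqref{hull}, for large $n$ the domain $\Omega$ meets the bounded set $T(f^n(G))$. Hence it meets the boundary of this set, which lies in $f^n(\partial G)$. So $\ell$ is unbounded above on $\Omega$, contrary to Lemma \ref{level}. Thus $f$ and $g$ are locally proper, and Theorem \ref{proper} applies.
\end{proof}

\begin{lemma}\label{bad}
If $g^{-1}(\J(f))\not\subset\J(f)$, then there is $z\in\A(f)$ with $g(z)\in BO(f)$.
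\end{lemma}

\begin{proof}
We first show that $\J(f)=\partial\A(f)$. The proof of Theorem \ref{proper} shows that $f$ and $g$ are not both locally proper. So by Lemma \ref{basic}(iii) one of $M(r)$ and $M(r,g)$ is at least $\exp(r^c)$ for all large $r$.

Put $m=p+1$ and $F=f^m$. If $R_n\leq r<R_{n+1}$, then \eqref{compare} gives $M(r,g)\leq R_{n+m}\leq M^m(r)$. Also $M(r)\leq M^m(r)$. By \eqref{hull}, for large $r$ we therefore have
\[
M(4r,F)\geq4M^m(r)\geq\exp(r^c).
\]
So $\J(F)=\partial\A(F)$ by Theorem \ref{julia}(iv). The first inequality holds for all $r\geq R_0$, and it shows that $4R_{mn}\leq M^n(4R_0,F)\leq R_{mn+1}$. Hence $\A(F)=\{\ell>-\infty\}=\A(f)$. As $\J(F)=\J(f)$, we get $\J(f)=\partial\A(f)$.

By assumption there is a disc $D$, disjoint from $\J(f)$, such that $g(D)$ meets $\J(f)$. By Theorem \ref{julia}(iii) the open set $g(D)$ meets both $\A(f)$ and $BO(f)$. Since $g^{-1}(\A(f))\subset\A(f)$, the disc $D$ meets $\A(f)$. It does not meet $\partial\A(f)$, so $D\subset\A(f)$. Any $z\in D$ with $g(z)\in BO(f)$ is as required.
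\end{proof}

\section{Proof of Theorem \ref{main}(a) and (b)}

We need two lemmas on maps with finitely many tracts. Let $\gamma_0,\dots,\gamma_q$, where $q\geq1$, be disjoint simple curves tending to $\infty$. Take a circle $\{|z|=r\}$ that meets all of them. The parts of the curves after their last points on this circle divide $\{|z|>r\}$ into $q+1$ domains, which we call \textit{sectors}.

\begin{lemma}\label{sectors}
Let $\varphi$ be a quasiregular map with at most $q$ tracts which is bounded on $\gamma_0,\dots,\gamma_q$.
\begin{enumerate}
\item[(i)] The map $\varphi$ is bounded in one of the sectors.
\item[(ii)] Let $L$ be a compact set with connected complement, and let $G\supset L$ be open. If $\varphi(\gamma_i)\subset L$ for all $i$, then two of the curves lie in the same component of $\varphi^{-1}(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ exceed the supremum of $|\varphi|$ on the curves and the circle. Each sector in which $\varphi$ is unbounded contains a component of $\{|\varphi|>R\}$. This proves (i).

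For (ii), let $S$ be a sector in which $\varphi=\Phi\circ\chi$ is bounded. Then $\chi(S)$ is a Jordan domain on the sphere. Map it conformally onto a half-plane, with $\infty$ corresponding to $\infty$. For any polynomial $P$, the Poisson representation of the bounded holomorphic function $P\circ\Phi$ gives
\[
\limsup_{z\to\infty,\ z\in\overline S}|P(\varphi(z))|\leq\max_L|P|.
\]
Since $L$ is polynomially convex, every limit value of $\varphi$ as $z\to\infty$ in $\overline S$ lies in $L$. So $\varphi(z)\in G$ for all large $z\in\overline S$. A crosscut of $S$ close to $\infty$ now joins the two curves bounding $S$ within $\varphi^{-1}(G)$.
\end{proof}

\begin{lemma}\label{transfer}
If $f$ is locally proper and $g$ has finitely many tracts, then $g$ is locally proper.
\end{lemma}

\begin{proof}
Suppose not, and let $g$ have at most $q$ tracts. Choose a large $R$, regular for $g$, such that $|g|\neq R$ at every critical value of $f$. By Lemma \ref{basic}(ii) there is a simple curve $\gamma$ tending to $\infty$ on which $|g|=R$. It avoids the critical values of $f$.

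The initial point of $\gamma$ has infinitely many preimages under $f$, as in Lemma \ref{critical}. So $\gamma$ has $q+1$ disjoint lifts $\gamma_0,\dots,\gamma_q$ under $f$, and these are simple curves tending to $\infty$. Each $g(\gamma_i)$ is connected, and $f(g(\gamma_i))=g(\gamma)$ is bounded. As $f$ is locally proper, $g(\gamma_i)$ is bounded. By Lemma \ref{sectors}(i), $g$ is bounded in a sector $S$. Then $g\circ f=f\circ g$ is bounded in $S$, that is, $g$ is bounded on $f(S)$.

The set $f(\partial S)$ lies in the union of $\gamma$ and a compact set $Q$. Some homeomorphism of the plane takes $\gamma$ to a ray, so we may enlarge $Q$ to make $X=\C\setminus(\gamma\cup Q)$ connected. The set $f(S)$ is open and unbounded, so there is $s\in S$ with $f(s)\in X$. Every path in $X$ starting at $f(s)$ has a lift starting at $s$, and this lift cannot meet $\partial S$. Hence $f(S)\supset X$. But then $g$ is bounded on $X\cup\gamma\cup Q=\C$, a contradiction.
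\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a) and (b)]
Assume that the interior of $\A(f)$ has no unbounded component, or that $f$ and $g$ have finitely many tracts. By Lemma \ref{basic}(iv) the latter includes the case of finite lower order. By Lemma \ref{fatou} and symmetry it is enough to prove that $g^{-1}(\J(f))\subset\J(f)$. Suppose that this fails. We will show that $f$ and $g$ are locally proper. This is a contradiction, because the inclusion was established for such maps in the proof of Theorem \ref{proper}.

Let $z$ be given by Lemma \ref{bad} and put $z_j=f^j(z)$. Then for some $\rho>0$,
\[
\ell(z_j)=\ell(z)+j\to\infty\qquad\text{and}\qquad g(z_j)=f^j(g(z))\in B(\rho)\text{ for all }j.
\]
Let $\varphi$ be $f$ or $g$, and let $R>\max\{\rho,M(\rho,\varphi)\}$. Let $\Omega$ be the component of $\varphi^{-1}(B(R))$ containing $B(\rho)$. Any given component of the preimage of a disc under $\varphi$ lies in $\Omega$ once $R$ is large. So $\varphi$ is locally proper if $\Omega$ is bounded for arbitrarily large $R$.

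Let $W_j$ be the component of $(\varphi\circ g)^{-1}(B(R))$ containing $z_j$. It is a component of $g^{-1}(\Omega)$. If it is bounded, then $\Omega=g(W_j)$ is bounded. To prove that $\varphi$ is locally proper, it therefore suffices to find a bounded $W_j$ for arbitrarily large $R$.

\smallskip
\textit{Case 1: the interior of $\A(f)$ has no unbounded component.} Lemma \ref{level}, applied to $\varphi\circ g$, shows that for large $j$ we have $\ell\geq\ell(z_j)-1$ on $W_j$. So $W_j$ is a domain contained in $\A(f)$, and hence it is bounded. This holds for both choices of $\varphi$, so $f$ and $g$ are locally proper.

\smallskip
\textit{Case 2: $f$ and $g$ have at most $q$ tracts.} By Lemma \ref{transfer} we need only treat $\varphi=f$. Take $R$ regular for $g$ and for $f\circ g$. Let $U_i$ and $U_i'$ be the components of $g^{-1}(B(R))$ and $g^{-1}(B(R+1))$ that contain $z_{3i}$, so that $\overline{U_i}\subset U_i'$. By Lemma \ref{level}, for large $i$ the function $\ell$ differs from $\ell(z)+3i$ by at most $1$ on $U_i'$. Hence the domains $U_i'$, for large $i$, are pairwise disjoint.

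If $U_i$ is unbounded, then by Lemma \ref{basic}(ii) its boundary contains a simple curve tending to $\infty$. This curve lies in $U_i'$ and is mapped by $g$ into $\overline{B(R)}$. By Lemma \ref{sectors}(ii), with $L=\overline{B(R)}$ and $G=B(R+1)$, this happens for at most $q$ large values of $i$. So we can choose a set $I$ of $q+1$ indices such that the $U_i$, $i\in I$, are bounded Jordan domains and the $U_i'$, $i\in I$, are disjoint.

Since $f\circ g=g\circ f$, we have $f(W_{3i-1})\subset U_i$. Suppose that $W_{3i-1}$ is unbounded for every $i\in I$. Then its boundary contains a simple curve $\gamma_i$ tending to $\infty$, and $f(\gamma_i)\subset\overline{U_i}$. Put
\[
L=\bigcup_{i\in I}\overline{U_i},\qquad G=\bigcup_{i\in I}U_i'.
\]
The set $L$ is a union of disjoint closed Jordan discs, so its complement is connected. The $q+1$ curves $\gamma_i$ lie in different components of $f^{-1}(G)$. This contradicts Lemma \ref{sectors}(ii) for $f$. Hence some $W_{3i-1}$ is bounded, and $f$ is locally proper.
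\end{proof}

\section{Examples and the remaining case}

\begin{enumerate}
\item Bergweiler \cite{Berg2} constructed an entire function $f$ that has a multiply connected wandering domain and also a simply connected fast escaping one. Neither Theorem \ref{old} nor the main theorem of \cite{BRS} applies to it. By Corollary \ref{entire}, every transcendental entire function that commutes with $f$ has the same Julia set as $f$.

\item Unbounded fast escaping wandering domains do exist, as shown by Evdoridou, Gl\"ucksam and Pardo-Sim\'on \cite{EGP}. Theorem \ref{main}(b) allows such domains. It also allows infinite order, provided that the number of tracts is finite.
\end{enumerate}

Theorem \ref{main} leaves the following case open in the plane. If $\J(g)\not\subset\J(f)$, then the interior of $\A(f)$ has an unbounded component, neither $\A_R(f)$ nor $\A_R(g)$ is a spider's web, and one of the two maps has infinitely many tracts, hence infinite lower order. We do not know whether this can happen. In dimensions $d\geq3$ we know of no substitute for Theorem \ref{ritt}, and the hypothesis of Theorem \ref{old} remains.

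\end{document}
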